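\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\cg}{\mathrm{cov.gon}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lmm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Irrationality of Shimura surfaces]{Spectral gaps and the irrationality of Shimura surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

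\begin{document}

\begin{abstract}
We prove that the covering gonality and the degree of irrationality of an irreducible congruence quotient of the $2$-ball or the bidisc lie between two absolute multiples of its volume. This extends the theorem of Zograf and Abramovich from modular curves to Shimura surfaces. The lower bound comes from an inequality of Li--Yau type: if the first eigenvalue exceeds $1/4$ and the Laplacian on $1$-forms has a spectral gap, then, away from negative curves, canonical forms separate a number of points proportional to the volume. The threshold $1/4$ cannot be lowered.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

Let $X$ be an irreducible complex algebraic variety of dimension $n$. Its degree of irrationality and its covering gonality are the birational invariants
\begin{align*}
\irr(X)&=\min\left\{d:\text{there is a dominant rational map $X\dashrightarrow\mathbb{P}^n$ of degree $d$}\right\},\\
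\cg(X)&=\min\left\{d:\text{a general point of $X$ lies on a curve of gonality $d$}\right\}.
\end{align*}
One always has $\cg(X)\leq\irr(X)$, and for a curve both numbers equal the gonality. We refer to Bastianelli--De Poi--Ein--Lazarsfeld--Ullery \cite{bdelu} and to the survey of Chen--Martin \cite{cm}.

For curves, the gonality is controlled by the Laplacian. Yang--Yau \cite{yy} and Li--Yau \cite{ly} proved that $8\pi\,\mathrm{gon}(X)\geq\lambda_1(X)\,\mathrm{Area}(X)$. Zograf \cite{zog} and Abramovich \cite{abr} combined this with Selberg's bound $\lambda_1\geq3/16$, and showed that the gonality of a congruence modular curve is comparable to its area. Ellenberg--Hall--Kowalski \cite{ehk} gave arithmetic applications of the same principle, and Cornelissen--Kato--Kool \cite{ckk} found a non-archimedean version.

The problem of relating measures of irrationality to Riemannian invariants in higher dimension is raised in \cite[Section 4]{bdelu}. The proof for curves does not extend, since the energy of a rational map of surfaces is not bounded by its degree. For Shimura varieties, Hwang--To \cite{ht}, Bakker--Tsimerman \cite{bt} and Brunebarbe \cite{bru} proved that the least gonality of a curve tends to infinity along various congruence towers; see \cite{mem} for recent bounds on degrees of subvarieties. These results concern all curves, and not only those which move. Their effective forms rest on the injectivity radius or on ramification at the boundary, and give only a fractional power of the volume. For instance, the bound of \cite[Theorem 1.4]{bru} for the Siegel variety $A_g(N)$ is $N/6g$, whereas the volume has order $N^{g(2g+1)}$.

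In this paper we determine the order of magnitude of both invariants for all congruence Shimura surfaces. Let $\DD$ be the ball $\mathbb{B}^2$ or the bidisc $\mathbb{D}^2$, with the invariant K\"ahler form $\omega=\ddb\rho$, where
$$\rho=-2\log(1-|z|^2)\ \text{ on }\mathbb{B}^2,\qquad \rho=-2\log(1-|z_1|^2)-2\log(1-|z_2|^2)\ \text{ on }\mathbb{D}^2 .$$
Thus the ball, and each factor of the bidisc, has holomorphic sectional curvature $-1$. Volumes are taken with respect to $d\Vol=\omega^2/2$.

\begin{definition}[Congruence surface]
Let $\mathbf{G}$ be a simply connected $\mathbb{Q}$-almost simple algebraic group, with a surjection $\mathbf{G}(\mathbb{R})\to\Aut(\DD)^\circ$ whose kernel is compact. If a lattice $\Gamma\subset\Aut(\DD)^\circ$ contains the image of a congruence subgroup of $\mathbf{G}(\mathbb{Q})$, we call $X=\Gamma\backslash\DD$ a congruence surface.
\end{definition}

The lattice may have torsion and need not be cocompact. Hilbert modular surfaces, quaternionic Shimura surfaces, Picard modular surfaces and compact unitary Shimura surfaces are all included. Our main result is the following.

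\begin{thm}
\label{thmmain}
There are absolute constants $c,C>0$ such that every congruence surface $X$ satisfies
$$c\,\Vol(X)\leq\cg(X)\leq\irr(X)\leq C\,\Vol(X).$$
\end{thm}

The constants depend neither on the level nor on $\mathbf{G}$. The upper bound is a quick consequence of known results, and the content of the theorem is the lower bound. Let $F$ be a real quadratic field of discriminant $d_F$. By Siegel's formula, the Hilbert modular surface of $F$ has volume $2\pi^{-2}\zeta_F(2)d_F^{3/2}$, and $1<\zeta_F(2)<\zeta(2)^2$. This gives a statement at level one.

\begin{coro}
The covering gonality and the degree of irrationality of $\mathrm{SL}_2(\mathcal{O}_F)\backslash\mathbb{H}^2$ lie between two absolute positive multiples of $d_F^{3/2}$.
\end{coro}

The congruence hypothesis enters the proof only through two spectral bounds.

\begin{definition}[Surface with gaps]
\label{defgap}
Let $\Gamma\subset\Aut(\DD)^\circ$ be a torsion free cocompact lattice, or a neat irreducible arithmetic lattice. We say that $X=\Gamma\backslash\DD$ has gaps $(\lambda,\mu)$ if the $L^2$ spectrum of the Hodge Laplacian lies in $\{0\}\cup[\lambda,\infty)$ on functions, and in $\{0\}\cup[\mu,\infty)$ on $1$-forms.
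\end{definition}

For such a surface, let $\bar X$ be a smooth projective toroidal compactification, with $\bar X=X$ in the compact case. A curve in $X$ means a closed irreducible analytic curve $\Sigma$. Its degree is $\deg\Sigma=\int_\Sigma\omega$, and its closure in $\bar X$ is denoted by $\bar\Sigma$.

\begin{thm}
\label{thmgap}
For any $\lambda>1/4$ and $\mu>0$ there are constants $c,C>0$ with the following property. Let $X$ have gaps $(\lambda,\mu)$, and put $V=\Vol(X)$.
\begin{enumerate}
\item Every curve $\Sigma\subset X$ with $\deg\Sigma\leq cV$ has $\bar\Sigma^2<0$.
\item Let $x_1,\dots,x_N\in X$ be distinct points, let $k_1,\dots,k_N\geq0$ be integers, and put $S=\sum_i(k_i+1)^2$. Suppose that $S\leq cV$, and that no $x_i$ lies on a curve of degree at most $C\sqrt{SV}$. Then there is a section of $K_{\bar X}$ with arbitrarily prescribed $k_i$-jet at every $x_i$.
\item We have $\cg(X)\geq cV$.
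\end{enumerate}
\end{thm}

\begin{rmk}
Part (3) is false for every $\lambda<1/4$. Hide--Magee \cite{hm} constructed closed hyperbolic surfaces $Y_i$ with genus tending to infinity and $\lambda_1(Y_i)\to1/4$. Let $Y$ be a fixed closed hyperbolic surface with $\lambda_1(Y)>1/4$, for example the Bolza surface. For large $i$ the product $Y\times Y_i$ has gaps $(\lambda,\lambda)$. Its volume tends to infinity, and it is covered by copies of $Y$.
\end{rmk}

Part (2) resembles Reider's theorem \cite{rei}, but it concerns the canonical bundle itself, with no positive twist. Yeung \cite{yeu} showed that the canonical bundle becomes very ample in towers of growing injectivity radius. Here nothing is assumed about the injectivity radius or the distances between the points, and the number of points is a fixed fraction of the volume.

As in Tian's peak section method \cite{tian}, we cut off local sections and correct them by an $L^2$ estimate with a singular weight. Since there is no positive twist, the weight must have some negative curvature. The gap on $1$-forms absorbs this curvature in the region where the weight is moderate. So we need a weight which is plurisubharmonic wherever it is very negative on average. The key step, Proposition \ref{propintegrability}, is a uniform $L^p$ bound with $p>1$ for $\omega$-plurisubharmonic functions, and this is where $\lambda>1/4$ is used. It implies that positive currents in the class of $\omega$ cannot concentrate on sets of small relative volume. The duality argument of Chiose \cite{chi}, Xiao \cite{xiao} and Popovici \cite{pop} turns this into strictly plurisubharmonic functions on such sets, and a fixed point theorem then gives the weight. In dimension $n\geq3$ one would need the same non-concentration for $(n-1)$-th powers of K\"ahler forms. We do not treat that case.

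Section \ref{prelim} fixes notation and quotes the results we use. Section \ref{integrability} proves the $L^p$ bound and part (1) of Theorem \ref{thmgap}. The weights are constructed in Section \ref{weights}. Section \ref{peak} contains the $L^2$ estimate and the rest of the proof of Theorem \ref{thmgap}, and Theorem \ref{thmmain} is deduced in Section \ref{congruence}.

\section{Preliminaries}
\label{prelim}

Until the end of Section \ref{peak}, $X$ is a surface with gaps $(\lambda,\mu)$, where $\lambda>1/4$ and $\mu>0$. A constant is a positive number depending only on $\lambda$ and $\mu$, and the constants $c,C$ may change from line to line. We write $V=\Vol(X)$ and $dm=V^{-1}d\Vol$. The gap on functions is the Poincar\'e inequality
\begin{equation}
\label{poincare}
\lambda\left(\int_Xf^2dm-\Big(\int_Xf\,dm\Big)^2\right)\leq\int_X|df|^2dm,\qquad f\in W^{1,2}(X).
\end{equation}
A quasi-plurisubharmonic function $u\not\equiv-\infty$ is called $\omega$-psh if $\omega_u=\omega+\ddb u\geq0$. We use two classes of functions on $X$:
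$$\PP=\left\{u\ \omega\text{-psh}:\max(u,0)\in L^2(X)\right\},\qquad
\QQ=\Big\{\psi\ \omega\text{-psh}:\psi\leq0,\ \int_X\psi\,dm\geq-1\Big\}.$$
By the compactness theorem for plurisubharmonic functions and Fatou's lemma, $\QQ$ is a compact convex subset of $L^1_{\mathrm{loc}}(X)$.

\subsection{The compactification}
\label{subseccompact}
\hfill

Let $D=\bar X\setminus X$ and $L=K_{\bar X}+D$. Put $a=4\pi/3$ for the ball and $a=2\pi$ for the bidisc. The following facts are clear when $X$ is compact, and follow from Mumford's work \cite[Sections 1 and 3]{mum} otherwise. The bundle $L$ is the pullback of an ample $\mathbb{Q}$-line bundle on the Baily--Borel compactification $X^*$, so it is nef. There is a smooth closed form $\theta$ on $\bar X$, of class $a\,c_1(L)$, such that $\omega=\theta+\ddb\varphi$ on $X$. The function $\varphi$ has at most log-log growth along $D$ and $\omega$ has Poincar\'e growth, so $\varphi\in L^2(X)$. Moreover,
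$$[\theta]^2=2V,\qquad[\theta]\cdot\bar\Sigma=\deg\Sigma$$
for every curve $\Sigma\subset X$. Note that $\bar\Sigma$ is algebraic by the Remmert--Stein theorem, because $X^*\setminus X$ is finite.

A closed positive current $T\in[\theta]$ on $\bar X$ has the form $\theta+\ddb v$ with $v$ bounded above. Hence
\begin{equation}
\label{currentpotential}
T|_X=\omega_u,\qquad\text{where } u=v-\varphi\in\PP .
\end{equation}

\subsection{Local estimates}
\hfill

All local estimates are made on $\DD$, so they remain uniform in the cusps. Let $B_R(x)\subset\DD$ be the geodesic ball of radius $R$, and $v_R$ its volume. For a positive measure $\nu$ on $X$, let $\MM_R\nu(x)$ be the mass which the lift of $\nu$ gives to $B_R(\tilde x)$, where $\tilde x$ lies over $x$. For a function $f\geq0$ we put $\MM_Rf=\MM_R(f\,d\Vol)$. Unfolding gives $\int_Xf\,\MM_R\nu\,d\Vol=\int_X\MM_Rf\,d\nu$. Let $E^+$ denote the open $1$-neighborhood of a Borel set $E\subset X$. Taking $f=1$ and $f=1_{E^+}$, we obtain
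\begin{equation}
\label{unfold}
\int_X\MM_R\nu\,d\Vol=v_R\,\nu(X),\qquad v_1\,\nu(E)\leq\int_{E^+}\MM_1\nu\,d\Vol .
\end{equation}

\begin{lmm}
\label{lmmlocal}
Let $\psi\leq0$ be $\omega$-psh on $X$, and let $x\in X$.
\begin{enumerate}
\item $\MM_4(-\psi)(x)\leq C(1-\psi(x))$.
\item $\MM_1(\omega_\psi\wedge\omega)(x)\leq C\left(1+\MM_2(-\psi)(x)\right)$.
\item For each $t>0$ there are $\tau,C_t>0$, depending only on $t$, such that $\MM_1(-\psi)(x)\leq t$ implies $\MM_{1/2}(e^{-\tau\psi})(x)\leq C_t$.
\end{enumerate}
\end{lmm}

\begin{proof}
Lift to $\DD$ and move $\tilde x$ to the origin. Then $\psi+\rho$ is plurisubharmonic. Part (1) is the sub-mean value inequality on a Euclidean ball or bidisc containing $B_4(0)$. Part (2) is integration by parts against a fixed cut-off function. Part (3) is the uniform version of Skoda's integrability theorem for compact families of plurisubharmonic functions; see \cite[Chapter 2]{gz}.
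\end{proof}

We also fix a smoothing kernel. Let $k(x,y)$ be the $\Aut(\DD)^\circ$-invariant function on $\DD\times\DD$ for which $k(x,0)$ is proportional to $e^{-2\rho(x)}$ and $\int_\DD k(x,y)\,d\Vol(y)=1$. It is symmetric, and $\int_\DD k(x,y)\dist(x,y)\,d\Vol(y)$ is finite. The function $\rho$ equals $4\log\cosh(r/2)$, with $r$ the distance to the origin, or is a sum of two such functions on the factors. So its gradient and Hessian are bounded, and
\begin{equation}
\label{kernel}
|\nabla_xk|+|\nabla_x^2k|\leq Ck .
\end{equation}

\subsection{Duality and regularization}
\hfill

We quote two results on a compact complex surface $M$ with a Hermitian form $\sigma$. In neither of them is the form $\alpha$ assumed to be closed.

\begin{lmm}[Lamari {\cite[Lemme 3.3]{lam}}]
\label{lmmlamari}
Let $\alpha$ be a smooth real $(1,1)$-form on $M$. Suppose that $\int_M\alpha\wedge\Omega\geq0$ for every Hermitian form $\Omega$ with $\partial\dbar\Omega=0$. Then $\alpha+\ddb v\geq0$ for some real distribution $v$.
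\end{lmm}

\begin{lmm}[Demailly \cite{dem1}; see also {\cite[Theorem 2]{bk}}]
\label{lmmregular}
Let $\alpha$ be a continuous real $(1,1)$-form on $M$, and let $f$ be a bounded quasi-plurisubharmonic function with $\alpha+\ddb f\geq0$. Then there are smooth functions $f_l\searrow f$ and numbers $\eta_l\to0$ such that $\alpha+\ddb f_l\geq-\eta_l\sigma$.
\end{lmm}

\section{Integrability of quasi-plurisubharmonic functions}
\label{integrability}

\subsection{A uniform $L^p$ bound}
\hfill

The diameter of $X$ is not bounded, so we cannot normalize a function by subtracting its supremum. We subtract a majorant with bounded Hessian instead.

\begin{lmm}
\label{lmmmajorant}
There is a constant $b_0\geq1$ such that every $u\in\PP$ has a majorant $g\in C^2(X)$ with $\ddb g\leq(b_0-1)\omega$ and $m\{g-u\leq b_0\}\geq1/4$.
\end{lmm}

\begin{proof}
After adding a number to $u$, we may assume that $0$ is a median of $u$. The function $u^+=\max(u,0)$ is $\omega$-psh and locally bounded. Hence it lies in $W^{1,2}_{\mathrm{loc}}$, and its Laplacian is at least $-4$:
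\begin{equation}
\label{weaklaplace}
\int_X\langle du^+,df\rangle\,dm\leq4\int_Xf\,dm
\end{equation}
for all compactly supported $0\leq f\in W^{1,2}$. Take $f=\eta^2u^+$, where $\eta$ runs through an exhausting sequence of cut-off functions with $|d\eta|\leq1$. Since $u^+\in L^2$, we get $du^+\in L^2$. Therefore \eqref{weaklaplace} holds for all $0\leq f\in W^{1,2}(X)$.

For $t\geq0$, let $f=\min((u-t)^+,64)$. Then \eqref{weaklaplace} gives $\int|df|^2dm\leq256\,m\{u>t\}$. As $f$ vanishes on a set of measure at least $1/2$, the left side of \eqref{poincare} is at least $\frac18\int f^2dm\geq512\,m\{u>t+64\}$. Thus $m\{u>t+64\}\leq\frac12m\{u>t\}$. With $\beta=1/128$, it follows that $\int_Xe^{\beta u}dm\leq C$.

The function
$$F(x)=\int_\DD k(x,y)e^{\beta u(y)}d\Vol(y)$$
descends to $X$, and $\int_XF\,dm=\int_Xe^{\beta u}dm\leq C$ by unfolding. By \eqref{kernel}, $F$ is finite everywhere and of class $C^2$, with $|\nabla F|+|\nabla^2F|\leq CF$. Moving $x$ to the origin and applying the sub-mean value inequality to $e^{\beta(u+\rho)}$, we find $e^{\beta u}\leq C_1F$ for a constant $C_1$. So $g=\beta^{-1}\log(C_1F)$ is a majorant of $u$ with $|\nabla^2g|\leq C$. By Markov's inequality, $g\leq C$ outside a set of measure $1/4$. Since $m\{u\geq0\}\geq1/2$, we have $m\{g-u\leq C\}\geq1/4$.
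\end{proof}

Fix constants $s$ and $p$ with $1/2<s<\sqrt\lambda$ and $1<p<2s$. The next lemma is a form of the concentration estimates of Gromov--Milman \cite{gm} and Brooks \cite{bro}. We include the proof because the exponent matters.

\begin{lmm}
\label{lmmconcentration}
If $m(E)\geq1/4$ and $r=\dist(\cdot,E)$, then $\int_Xe^{2sr}dm\leq C$.
\end{lmm}

\begin{proof}
Let $r_j=\min(r,j)$. Since $r_j$ vanishes on $E$, \eqref{poincare} gives $\frac\lambda4\int r_j^2dm\leq1$. Hence $m\{r>R\}\leq16/R^2$. Put $f=e^{sr_j}$, and take norms with respect to $m$. As $|df|\leq sf$, \eqref{poincare} gives $\|f\|_2\leq C_1\|f\|_1$ with $C_1^2=\lambda/(\lambda-s^2)$. On the other hand, $\|f\|_1\leq e^{sR}+4R^{-1}\|f\|_2$. Choosing $R=8C_1$, we get $\|f\|_2\leq2C_1e^{sR}$. Now let $j\to\infty$.
\end{proof}

We compare this with Harnack's inequality on holomorphic discs, whose exponent is $1$.

\begin{prop}
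\label{propintegrability}
There is a constant $b\geq1$ such that for every $u\in\PP$ we can find $\psi\in\QQ$ with
$$u-b\psi\in C^2(X),\qquad\omega_u\leq b\,\omega_\psi,\qquad\int_X\big(\MM_2(-\psi)\big)^pdm\leq C.$$
\end{prop}

\begin{proof}
Let $g$ be given by Lemma \ref{lmmmajorant}, and put $h=(g-u)/b_0\geq0$. Then $-h$ is $\omega$-psh, and $E=\{h\leq1\}$ has measure at least $1/4$. Let $r=\dist(\cdot,E)$. We claim that
\begin{equation}
\label{harnack}
\MM_2h\leq C(1+r)e^r .
\end{equation}

Work on $\DD$. Given $x$, choose $y$ with $h(y)\leq1$ and $d=\dist(x,y)\leq r(x)+1$. There is a holomorphic map $\iota:\mathbb{D}\to\DD$ with $\iota^*\omega\leq2\omega_{\mathbb{D}}$, $\iota(0)=y$ and $\iota(z_0)=x$, where $z_0$ is at hyperbolic distance at most $d$ from $0$. For the ball we take a complex geodesic. For the bidisc we may assume that $y=0$ and $x=(z_0,qz_0)$ with $|q|\leq1$, and we take $\iota(z)=(z,qz)$.

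The potential $\rho_{\mathbb{D}}=-2\log(1-|z|^2)$ of $\omega_{\mathbb{D}}$ is at most $2t$ on the hyperbolic circle of radius $t$ about $0$. The function $2\rho_{\mathbb{D}}-h\circ\iota$ is subharmonic, and its value at $0$ is at least $-1$. So the mean of $h\circ\iota$ on this circle is at most $1+4t$. The integral of $h\circ\iota$ over the hyperbolic disc of radius $d+1$ is therefore at most $C(1+d)e^d$. That disc contains the disc of radius $1$ about $z_0$, in which we can thus find $z_1$ with $h(\iota(z_1))\leq C(1+d)e^d$. Since $B_2(x)\subset B_4(\iota(z_1))$, Lemma \ref{lmmlocal}(1) gives \eqref{harnack}.

As $p<2s$, Lemma \ref{lmmconcentration} and \eqref{harnack} show that $\int_X(\MM_2h)^pdm\leq C$. By \eqref{unfold}, $\int_Xh\,dm\leq C_2$ for a constant $C_2\geq1$. Take $b=C_2b_0$ and $\psi=(u-g)/b=-h/C_2$. Then $b\,\omega_\psi-\omega_u=(b-1)\omega-\ddb g\geq0$, and all the assertions follow.
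\end{proof}

\subsection{Non-concentration of positive currents}
\hfill

\begin{coro}
\label{corononconcentration}
For every closed positive current $T\in[\theta]$ on $\bar X$ and every Borel set $E\subset X$,
$$\int_ET\wedge\omega\leq C\,m(E^+)^{1-1/p}\,V .$$
\end{coro}

\begin{proof}
Write $T|_X=\omega_u$ as in \eqref{currentpotential}, and let $\psi$ be given by Proposition \ref{propintegrability}. By \eqref{unfold} and Lemma \ref{lmmlocal}(2),
$$\int_ET\wedge\omega\leq b\int_E\omega_\psi\wedge\omega\leq CV\int_{E^+}\big(1+\MM_2(-\psi)\big)\,dm .$$
It remains to apply H\"older's inequality.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmgap}(1):}
Suppose that $\bar\Sigma^2\geq0$. Put $t=V/(2\deg\Sigma)$ and $\xi=[\theta]-t[\bar\Sigma]$. Then $\xi^2\geq2V-V>0$ and $\xi\cdot[\theta]>0$. Since $[\theta]$ is nef, the Riemann--Roch theorem shows that $\xi$ is big. So there is a closed positive current $T\in[\theta]$ with $T\geq t[\bar\Sigma]$, and $\int_\Sigma T\wedge\omega\geq V/2$.

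Let $\nu$ be the area measure of $\Sigma$. Lelong's lower bound for the area of an analytic curve in a ball gives $\MM_2\nu\geq c$ on $\Sigma^+$. By \eqref{unfold}, $m(\Sigma^+)\leq C\deg\Sigma/V$. Corollary \ref{corononconcentration} now gives $1/2\leq C(\deg\Sigma/V)^{1-1/p}$, so $\deg\Sigma/V$ is bounded below by a constant.
\qed

\section{Construction of the weights}
\label{weights}

We first produce a function in $\QQ$ which is strictly plurisubharmonic on a given set of small measure. The set may contain compact curves, so the function must be allowed to have poles. The use of Lemma \ref{lmmlamari} together with the Calabi--Yau theorem follows \cite{chi,xiao,pop}.

\begin{prop}
\label{propstrict}
There is a constant $\delta$ with the following property. If $\chi:X\to[0,1]$ is continuous and $m(\{\chi>0\}^+)\leq\delta$, then some $\psi\in\QQ$ satisfies $\omega_\psi\geq2\chi\omega$.
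\end{prop}

\begin{proof}
The function $\chi$ is a locally uniform limit of smooth functions with values in $[0,1]$ and compact support in $\{\chi>0\}$. Since $\QQ$ is compact, we may assume that $\chi$ is smooth and compactly supported. Then $\eta=\chi\omega$ is a smooth semipositive form on $\bar X$. By Corollary \ref{corononconcentration}, we can choose $\delta$ so that
\begin{equation}
\label{smallmass}
\int_{\bar X}T\wedge\eta\leq\frac{V}{2b}\qquad\text{for all closed positive }T\in[\theta].
\end{equation}

Let $\Omega$ be a $\partial\dbar$-closed Hermitian form on $\bar X$, and put $I=\int\eta\wedge\Omega$. We claim that $\int\theta\wedge\Omega\geq2bI$. The left side is nonnegative because $[\theta]$ is nef, so we may assume that $I>0$. Fix a K\"ahler form $\sigma$ on $\bar X$. For $t>0$ the class $[\theta+t\sigma]$ is K\"ahler, and its square exceeds $2V$. By Yau's theorem \cite{yau}, it contains a K\"ahler form $\Theta_t$ with
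$$\Theta_t^2=\frac{2V}{I}\,\eta\wedge\Omega+c_t\,\sigma^2,\qquad c_t>0.$$
Taking traces with respect to $\Theta_t$, we have $\eta\wedge\Omega\leq\frac12(\mathrm{tr}\,\eta)(\mathrm{tr}\,\Omega)\,\Theta_t^2$. Hence
$$\frac{\Theta_t\wedge\Omega}{\Theta_t^2}\cdot\frac{\Theta_t\wedge\eta}{\Theta_t^2}\geq\frac12\,\frac{\eta\wedge\Omega}{\Theta_t^2}\geq\frac VI\left(\frac{\eta\wedge\Omega}{\Theta_t^2}\right)^2 .$$
The Cauchy--Schwarz inequality and $\partial\dbar\Omega=0$ give
$$\int_{\bar X}(\theta+t\sigma)\wedge\Omega\cdot\int_{\bar X}\Theta_t\wedge\eta\geq VI .$$
Along a sequence $t\to0$, the forms $\Theta_t$ converge weakly to a closed positive current in $[\theta]$. So the claim follows from \eqref{smallmass}.

Lemma \ref{lmmlamari}, applied to $\theta-2b\eta$, yields a closed positive current $T\in[\theta]$ with $T\geq2b\eta$. Write $T|_X=\omega_u$, and take $\psi$ from Proposition \ref{propintegrability}. Then $b\,\omega_\psi\geq\omega_u\geq2b\chi\omega$.
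\end{proof}

Adding such a function to a weight removes its negative curvature on a given set, but also changes the set where the weight is very negative. We therefore look for a fixed point. Put $t_0=2v_3/\delta$.

\begin{definition}[Adapted weight]
\label{defadapted}
A function $\Psi\in\QQ$ is adapted if there is a continuous function $\zeta:X\to[0,1]$ such that $\ddb\Psi\geq-\zeta\omega$, and $\zeta=0$ wherever $\MM_2(-\Psi)\geq t_0$.
\end{definition}

\begin{prop}
\label{propadapted}
For every $\psi_0\in\QQ$ there is an adapted weight $\Psi\leq\psi_0/4$ which tends to $-\infty$ at infinity in $X$.
\end{prop}

The last condition is empty when $X$ is compact.

\begin{proof}
Let $r$ be the distance to a point of $X$. Applying \eqref{poincare} to its truncations shows that $r\in L^2(X)$. Put $\ell(x)=\int_\DD k(x,y)r(y)\,d\Vol(y)\geq0$. Since $r$ is Lipschitz and $\int_\DD\nabla_x^2k\,d\Vol(y)=0$, both $\ell-r$ and $\nabla^2\ell$ are bounded, by \eqref{kernel}. So a small negative multiple $\psi_\infty$ of $\ell$ belongs to $\QQ$ and tends to $-\infty$ at infinity. Set $\psi_1=(\psi_0+\psi_\infty)/2\in\QQ$.

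Fix a continuous function $\kappa:[0,\infty)\to[0,1]$ which is $0$ on $[0,t_0/2]$ and $1$ on $[t_0,\infty)$. For $\psi\in\QQ$, define
$$h_\psi=-\tfrac12(\psi_1+\psi),\qquad\chi_\psi=\kappa(\MM_2h_\psi),\qquad\Phi(\psi)=\left\{\psi'\in\QQ:\omega_{\psi'}\geq2\chi_\psi\,\omega\right\}.$$
The function $\chi_\psi$ is continuous, and $\{\chi_\psi>0\}^+\subset\{\MM_3h_\psi>t_0/2\}$. By \eqref{unfold} and Markov's inequality, the latter set has measure at most $2v_3/t_0=\delta$. So the convex set $\Phi(\psi)$ is nonempty, by Proposition \ref{propstrict}. Convergence of $\psi$ in $L^1_{\mathrm{loc}}$ implies locally uniform convergence of $\chi_\psi$, and hence $\Phi$ has closed graph.

By the Kakutani--Fan--Glicksberg theorem \cite{gli}, a correspondence with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. Choose $\psi\in\Phi(\psi)$, and put $\Psi=(\psi_1+\psi)/2\in\QQ$ and $\zeta=1-\chi_\psi$. Then
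$$\ddb\Psi\geq\tfrac12\big(-\omega+(2\chi_\psi-1)\omega\big)=-\zeta\omega ,$$
so $\Psi$ is adapted. Finally, $\Psi\leq(\psi_0+\psi_\infty)/4$.
\end{proof}

\section{Peak sections of the canonical bundle}
\label{peak}

\subsection{An $L^2$ estimate for adapted weights}
\hfill

In this subsection $\|\cdot\|$ is the unweighted $L^2$ norm with respect to $d\Vol$. Let $\tau$ be the constant of Lemma \ref{lmmlocal}(3) for $t=t_0$.

\begin{lmm}
\label{lmmsobolev}
Let $\Psi$ and $\zeta$ be as in Definition \ref{defadapted}, and let $0<\varepsilon\leq\tau/2$. If $\gamma$ is a $(1,0)$-form with $\gamma,\dbar\gamma\in L^2$, then
$$\int_X\zeta|\gamma|^2e^{-\varepsilon\Psi}d\Vol\leq C\left(\|\gamma\|^2+\|\dbar\gamma\|^2\right).$$
\end{lmm}

\begin{proof}
Suppose that $\zeta$ does not vanish identically on $B_{1/2}(x)\subset\DD$. Then $\MM_1(-\Psi)(x)\leq t_0$, and so $\MM_{1/2}(e^{-2\varepsilon\Psi})(x)\leq C$. We apply the Cauchy--Schwarz inequality, the embedding $W^{1,2}\subset L^4$ in real dimension four, and the interior elliptic estimate for $\dbar$ on $(1,0)$-forms. This gives
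$$\MM_{1/2}\big(\zeta|\gamma|^2e^{-\varepsilon\Psi}\big)(x)\leq C\|\gamma\|^2_{L^4(B_{1/2}(x))}\leq C\,\MM_1\big(|\gamma|^2+|\dbar\gamma|^2\big)(x).$$
For the other points $x$ the left side is zero. Integrate over $X$ and use \eqref{unfold}.
\end{proof}

\begin{prop}
\label{propl2}
There is a constant $\varepsilon_0\leq1$ with the following property. Let $\Psi$ be an adapted weight tending to $-\infty$ at infinity, let $0<\varepsilon\leq\varepsilon_0$, and put $\phi=\varepsilon\Psi$. Let $v=\dbar s_0$, where $s_0$ is a smooth compactly supported $(2,0)$-form, and assume that $e^{-\phi}v\in L^2$. Then there is a $(2,0)$-form $w$ with $\dbar w=v$ and
$$\int_X|w|^2e^{-\phi}d\Vol\leq C\,\|e^{-\phi}v\|^2 .$$
\end{prop}

\begin{proof}
We regularize the weight, prove a uniform estimate, and pass to the limit.

\smallskip

{\em Part 1.} We construct smooth functions $\phi_j$, $j\geq2$, each constant outside a compact subset of $X$, such that $\phi_j\to\phi$ in $L^1(X)$ and
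\begin{equation}
\label{smoothweight}
\max(\phi,-j)\leq\phi_j\leq1,\qquad\ddb\phi_j\geq-\left(\varepsilon\zeta+e^{-2j}\right)\omega .
\end{equation}
Since $\Psi\to-\infty$ at infinity, $\zeta$ has compact support, and $f=\max(\phi,-j-1)$ equals $-j-1$ near $D$. So $f$ extends to a bounded quasi-plurisubharmonic function on $\bar X$. It satisfies $\varepsilon\zeta\omega+\ddb f\geq0$, because $\phi$ and the constant $-j-1$ both do. Let $f_l\searrow f$ be given by Lemma \ref{lmmregular}. By Dini's argument, for large $l$ we have $f_l\leq1$ on $\bar X$, and $f_l\leq-j$ outside a compact set $K\subset X$ which does not depend on $l$.

Choose a smooth convex function $\kappa_j$ which is constant on $(-\infty,-j]$ and equal to the identity on $[-j+2,\infty)$. Then $0\leq\kappa_j'\leq1$ and $\kappa_j(t)\geq\max(t,-j)$. The function $\kappa_j(f_l)$ is constant outside $K$, and on $K$ the form $\sigma$ is bounded by a multiple of $\omega$. Hence $\phi_j=\kappa_j(f_l)$ satisfies \eqref{smoothweight} for large $l$. In $L^1(X)$ we have $\kappa_j(f_l)\to\kappa_j(\phi)$ as $l\to\infty$, and $\kappa_j(\phi)\to\phi$ as $j\to\infty$. So we can also arrange that $\phi_j\to\phi$.

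\smallskip

{\em Part 2.} Let $\|\cdot\|_j$ be the $L^2$ norm with weight $e^{-\phi_j}$, and let $\dbar^*_j$ be the corresponding adjoint. These norms are all equivalent to $\|\cdot\|$. Hence the closure $\mathcal{R}$ of the range of $\dbar$ in the space of $L^2$ forms of type $(2,1)$ does not depend on $j$. We claim that, if $\varepsilon_0$ is small and $j$ is large,
\begin{equation}
\label{apriori}
\|\alpha\|\leq C\,\|\dbar_j^*\alpha\|_j\qquad\text{for all }\alpha\in\mathcal{R}\cap\mathrm{Dom}\,\dbar^*_j .
\end{equation}

Write $\alpha=\gamma\wedge\omega$, where $\gamma$ has type $(1,0)$. The map $\gamma\mapsto\gamma\wedge\omega$ is a pointwise isometry, and $*\alpha=\pm\sqrt{-1}\gamma$. The Bochner--Kodaira--Nakano identity and \eqref{smoothweight} give
$$\|\dbar\alpha\|_j^2+\|\dbar^*_j\alpha\|^2_j\geq\|\dbar\gamma\|_j^2-\int_X\left(\varepsilon\zeta+e^{-2j}\right)|\gamma|^2e^{-\phi_j}d\Vol$$
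for smooth compactly supported $\alpha$. Since $X$ is complete, such forms are dense in $\mathrm{Dom}\,\dbar\cap\mathrm{Dom}\,\dbar^*_j$ for the graph norm; see \cite[Chapters VII and VIII]{dem2}. So the inequality holds on this domain, and $\dbar\gamma\in L^2$ there. For $\alpha$ as in \eqref{apriori} we have $\dbar\alpha=0$. Taking $\varepsilon_0\leq\tau/2$, and using \eqref{smoothweight} and Lemma \ref{lmmsobolev}, we obtain
\begin{equation}
\label{bochner}
\|\dbar^*_j\alpha\|_j^2\geq e^{-1}\|\dbar\gamma\|^2-C\left(\varepsilon+e^{-j}\right)\left(\|\gamma\|^2+\|\dbar\gamma\|^2\right).
\end{equation}

If $\gamma_0$ is an $L^2$ harmonic $(1,0)$-form, then $\gamma_0\wedge\omega$ is $L^2$ harmonic. By completeness, it is orthogonal to $\mathcal{R}$ for the unweighted inner product. Thus $\gamma$ is orthogonal to all $L^2$ harmonic $1$-forms. The Hodge Laplacian is twice the $\dbar$-Laplacian, so the gap on $1$-forms gives
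$$\mu\|\alpha\|^2=\mu\|\gamma\|^2\leq2\|\dbar\gamma\|^2 .$$
Together with \eqref{bochner}, this proves \eqref{apriori}.

\smallskip

{\em Part 3.} Let $\alpha\in\mathrm{Dom}\,\dbar_j^*$, and let $\alpha_1$ be its orthogonal projection to $\mathcal{R}$ for the weighted inner product. Then $\alpha-\alpha_1\in\ker\dbar_j^*$. Since $v\in\mathcal{R}$ and $\phi_j\geq\phi$, \eqref{apriori} gives
$$|\langle\alpha,v\rangle_j|=|\langle\alpha_1,v\rangle_j|\leq\|\alpha_1\|\,\|e^{-\phi}v\|\leq C\,\|\dbar^*_j\alpha\|_j\,\|e^{-\phi}v\| .$$
By the Riesz representation theorem, there is $w_j$ with $\dbar w_j=v$ and $\|w_j\|_j\leq C\|e^{-\phi}v\|$. As $\phi_j\leq1$, we may pass to a subsequence along which $w_j\to w$ weakly in $L^2$ and $\phi_j\to\phi$ almost everywhere. Then $\dbar w=v$. For each $t>0$, the forms $w_je^{-\max(\phi_j,-t)/2}$ converge weakly to $we^{-\max(\phi,-t)/2}$. So the latter form has norm at most $C\|e^{-\phi}v\|$, and we conclude by letting $t\to\infty$.
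\end{proof}

\subsection{Separation of jets and the covering gonality}
\hfill

\noindent\textbf{Proof of Theorem \ref{thmgap}(2):}
Put $\varepsilon=13ab\sqrt{S/V}$. We have $\varepsilon\leq\varepsilon_0$ when $c$ is small. Let $n_i=\lceil12b/\varepsilon\rceil(k_i+1)$. Then
$$\sum_in_i^2\leq\left(\frac{13b}{\varepsilon}\right)^2S=\frac{V}{a^2}<L^2 .$$
Since $L$ is nef, $h^0(\bar X,lL)=l^2L^2/2+O(l)$. So for large $l$ there is a divisor $H\in|lL|$ with multiplicity at least $ln_i$ at each $x_i$. Apply \eqref{currentpotential} to the current $\frac al[H]\in[\theta]$. As $a/2\pi\geq2/3$, we get $u\in\PP$ with $u\leq\frac23n_i\log|z|^2+O(1)$ in coordinates $z$ centered at $x_i$. Let $\psi_0\in\QQ$ be the function attached to $u$ by Proposition \ref{propintegrability}, and let $\Psi\leq\psi_0/4$ be given by Proposition \ref{propadapted}. Near $x_i$, the weight $\phi=\varepsilon\Psi$ satisfies
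\begin{equation}
\label{pole}
\phi\leq\frac{\varepsilon n_i}{6b}\log|z|^2+O(1)\leq(k_i+2)\log|z|^2+O(1).
\end{equation}

Normalize Lelong numbers so that $\log|z|$ has Lelong number $1$. Let $Z\subset X$ be the set where the Lelong number of $\phi$ is at least $1$. It is analytic by Siu's theorem \cite{siu}, and $e^{-2\phi}$ is locally integrable on $X\setminus Z$ by Skoda's theorem \cite{sko}. If $\Sigma\subset Z$ is a curve, then $\varepsilon\omega_\Psi\geq\pi[\Sigma]$, again by \cite{siu}. Since $\Psi\in\QQ$, \eqref{unfold} and Lemma \ref{lmmlocal}(2) give
$$\deg\Sigma\leq\frac\varepsilon\pi\int_X\omega_\Psi\wedge\omega\leq C_1\varepsilon V=13abC_1\sqrt{SV}$$
for a constant $C_1$. We take $C=13abC_1$ in the statement. Then each $x_i$ is an isolated point of $Z$.

Choose disjoint coordinate balls $U_i$ about the $x_i$ with $U_i\cap Z=\{x_i\}$. On $U_i$, choose a holomorphic $2$-form $s_i$ with the prescribed jet, and a compactly supported cut-off function $\eta_i$ equal to $1$ near $x_i$. Put $s_0=\sum_i\eta_is_i$. The support of $v=\dbar s_0$ is a compact subset of $X\setminus Z$, so $e^{-\phi}v\in L^2$. Let $w$ be given by Proposition \ref{propl2}. It is holomorphic near $x_i$, and $|w|^2|z|^{-2(k_i+2)}$ is integrable there by \eqref{pole}. Hence $w$ vanishes to order at least $k_i+1$ at $x_i$. The form $s_0-w$ is holomorphic and has the prescribed jets. It is square integrable because $\phi\leq0$, so it extends to a section of $K_{\bar X}$.
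\qed

\vspace{0.2cm}

The passage to the covering gonality is the usual trace argument; compare \cite[Section 1]{bdelu}.

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{thmgap}(3):}
Let $W\subset\bar X$ be the union of $D$ and of all irreducible curves with negative self-intersection. There are countably many such curves, since each is determined by its cohomology class. By parts (1) and (2), there is a constant $c'$ such that any $N\leq c'V$ points of $\bar X\setminus W$ impose independent conditions on $H^0(\bar X,K_{\bar X})$.

Let $d=\cg(X)$. There are a smooth family of projective curves $\pi:\mathcal{Y}\to B$ over a smooth curve, and a dominant morphism $F:\mathcal{Y}\to\bar X$, such that the general fiber has gonality $d$ and maps birationally to its image. Choose such a fiber $Y$, not contained in the ramification locus of $F$, and with $F(Y)\not\subset W$. Let $f:Y\to\mathbb{P}^1$ have degree $d$. All but countably many fibers of $f$ consist of $d$ points $y_1,\dots,y_d$ at which $f$ is finite, $f$ and $F$ are unramified, and whose images under $F$ are distinct points of $\bar X\setminus W$. Fix one such fiber.

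Let $s\in H^0(\bar X,K_{\bar X})$. Using a local coordinate on $B$, write $F^*s=\eta\wedge d\pi$ along $Y$, where $\eta$ is a holomorphic $1$-form on $Y$. The trace of $\eta$ under $f$ is a holomorphic $1$-form on $\mathbb{P}^1$, so it is zero:
$$\sum_{i=1}^d\frac{\eta}{df}(y_i)=0 .$$
Hence, if $s$ vanishes at $F(y_2),\dots,F(y_d)$, it also vanishes at $F(y_1)$. This forces $d>c'V$.
\qed

\section{Congruence surfaces}
\label{congruence}

It remains to verify the spectral hypotheses, which are known in the theory of automorphic forms.

\begin{prop}
\label{propautomorphic}
Let $\Gamma$ be the image of a neat congruence subgroup of $\mathbf{G}(\mathbb{Q})$. Then $X=\Gamma\backslash\DD$ has gaps $(3/8,\,9/100)$.
\end{prop}

\begin{proof}
Suppose first that $\DD=\mathbb{B}^2$. Bergeron--Clozel \cite[Introduction, Th\'eor\`eme 1 of the arXiv version]{bc} proved the following, for the metric with sectional curvatures in $[-4,-1]$. On every torsion free congruence quotient, the nonzero eigenvalues are at least $84/25$ on functions and at least $9/25$ on $1$-forms. For our metric these bounds become $21/25$ and $9/100$. If $X$ is not compact, its continuous spectrum comes from unitary principal series. These are tempered, so the continuous spectrum is contained in the spectrum of the ball, which is $[1,\infty)$ on functions and $[1/4,\infty)$ on $1$-forms.

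Now let $\DD=\mathbb{D}^2$ and $G=\mathrm{PSL}_2(\mathbb{R})^2$, with maximal compact subgroup $K_1\times K_2$. We use the following consequence of strong approximation, the Jacquet--Langlands correspondence \cite{jl} and the Gelbart--Jacquet bound \cite{gj}. The orthogonal complement $L^2_0$ of the constants in $L^2(\Gamma\backslash G)$ is a direct integral of representations $\pi_1\otimes\pi_2$, in which every spherical $\pi_i$ has Laplace eigenvalue at least $3/16$. Thus the Laplacian $\Delta_i$ of the $i$-th factor is at least $3/16$ on the $K_i$-invariant vectors of $L^2_0$.

The Hodge Laplacian of $X$ is the sum $\Delta_1+\Delta_2$ of the nonnegative Hodge Laplacians of the factors. So it is at least $3/8$ on functions of mean zero. It preserves the splitting of $1$-forms into multiples of $dz_1$, $d\bar z_1$, $dz_2$ and $d\bar z_2$. A multiple of $dz_1$ or of $d\bar z_1$ lifts to a $K_2$-invariant function on $\Gamma\backslash G$ with nonzero weight under $K_1$, and this function lies in $L^2_0$. Hence $\Delta_2\geq3/16$ on such forms. By symmetry, the Hodge Laplacian is at least $3/16$ on all $1$-forms.
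\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmmain}:}
Let $\Gamma'\subset\Gamma$ be the image of a neat congruence subgroup, let $e=[\Gamma:\Gamma']$, and put $X'=\Gamma'\backslash\DD$. The map $X'\to X$ is finite of degree $e$. Each component of the preimage of a curve of gonality $d$ has gonality at most $ed$. So Proposition \ref{propautomorphic} and Theorem \ref{thmgap}(3) give
$$e\cdot\cg(X)\geq\cg(X')\geq c\,\Vol(X')=c\,e\,\Vol(X),$$
with an absolute constant $c$. This is the lower bound.

For the upper bound, replace $\Gamma'$ by a subgroup of finite index which is normal in $\Gamma$. By Subsection \ref{subseccompact}, the Baily--Borel compactification $X'^*$ is log canonical, and its canonical divisor is ample with square $2\Vol(X')/a^2$. This divisor is the pullback of $K_{X^*}+\Delta$, where $\Delta$ is the branch divisor of the finite quotient map $X'^*\to X^*$, with coefficients in $\{1-1/j:j\in\mathbb{N}\}$. Hence $(X^*,\Delta)$ is log canonical, and $K_{X^*}+\Delta$ is ample with square $2\Vol(X)/a^2$. By Hacon--McKernan--Xu \cite[Theorem 1.3]{hmx}, there is an absolute integer $l$ such that $|\lfloor l(K_{X^*}+\Delta)\rfloor|$ defines a birational map for every such pair. Its image has degree at most $l^2(K_{X^*}+\Delta)^2$. A general linear projection of the image to $\mathbb{P}^2$ gives $\irr(X)\leq2l^2\Vol(X)/a^2$.
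\qed

\end{document}
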